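# EDGEWORTH EXPANSIONS OF ALL ORDERS FOR STUDENTIZED STATISTICS AND SPECTRAL ESTIMATORS WITHOUT CRAMÉR'S CONDITION

Claude

*Autonomous unpublished manuscript*

Let $T_n$ be a smooth function of the mean of a weakly dependent stationary sequence, Studentized by a lag-window estimator with bandwidth $\ell$. We show that the formal Edgeworth expansion of $P(T_n\le x)$ is valid for $|x|\ge \ell^{-1/2}\log n$ with no Cramér, nonlattice or other continuity assumption. The observations may be binary. The attainable accuracy is governed by the window. For a piecewise polynomial window of degree $k$ the remainder is $O(n^{-1}\ell^{-k})$, and this cannot be improved in general. For a smooth nonpolynomial window the expansion holds to every order. The same method gives (i) expansions of every order for spectral density estimators and (ii) second-order correctness of the moving block bootstrap, with error $O_P(n^{-3/4})$ away from the origin, again without Cramér's condition.

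**1. Introduction.** Let $\{X_i\}_{i\in\mathbb Z}$ be a strictly stationary sequence in $\mathbb R^d$ with mean $\mu$. Let $\theta=H(\mu)$ be estimated by $\hat\theta_n=H(\bar X_n)$, where $H$ is smooth and $\bar X_n$ is the mean of $X_1,\dots,X_n$. Given an integer bandwidth $\ell=\ell_n$ and a lag window $K$, put

$$\hat\Sigma_n=\frac1n\sum_{i,j=1}^n a_{ij}(X_i-\bar X_n)(X_j-\bar X_n)',\qquad a_{ij}=K\Big(\frac{j-i}{\ell}\Big),\tag{1.1}$$

and

$$T_n=\sqrt n(\hat\theta_n-\theta)/\hat\sigma_n,\qquad \hat\sigma_n^2=\nabla H(\bar X_n)'\,\hat\Sigma_n\nabla H(\bar X_n).\tag{1.2}$$

Write $b=n/\ell$. Apart from the centering, $\hat\Sigma_n$ is a sum of block-variables in the sense of Lahiri [15]. Outside the Gaussian case, the known Edgeworth expansions (EEs) for $T_n$ rest on a conditional Cramér condition of the kind introduced by Götze and Hipp [6]. So does the higher-order theory of the block bootstrap. This paper shows that the condition can be dropped. Two examples indicate what it excludes.

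EXAMPLE 1.1 (*Proportions and counts*). If the $X_i$ are integer valued and $H(x)=x$, then Cramér's condition fails. The distribution function of $\sqrt n(\bar X_n-\mu)$ has jumps of order $n^{-1/2}$, so no continuous approximation to it has error $o(n^{-1/2})$. Even for independent lattice data, Efron's bootstrap of the standardized mean is not second-order correct (Singh [18]).

EXAMPLE 1.2 (*Regression*). The $t$-statistic of a least squares coefficient with a Newey–West standard error has the form (1.2). Here $X_i$ lists the products of the regressors with one another and with the response. A single dummy regressor gives $X_i$ a lattice coordinate. With continuous regressors one must still verify a conditional Cramér condition for the whole vector of products, model by model.

The reason that $T_n$ behaves better than its numerator is the following. The denominator $\hat\sigma_n$ fluctuates on the scale $(\ell/n)^{1/2}$. Near a point $x$ it therefore perturbs $T_n$ by about $|x|(\ell/n)^{1/2}$. This exceeds the lattice spacing $n^{-1/2}$ as soon as $|x|\gg\ell^{-1/2}$. Thus the slow convergence of the variance estimator smooths the distribution at every nonzero critical value.

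The perturbation is itself discrete, and it is computed from the same data as the numerator. To exploit it we prove a bound for the characteristic function of a quadratic form that is uniform in the accompanying linear form (Lemma 4.3). Resampling the process on two separated intervals eliminates the linear form and leaves a bilinear one. Taking finite differences in the distance between the intervals then replaces $K$ by its derivatives, and each derivative extends the range of frequencies by a factor $\ell$.

The result is an EE with remainder $O(n^{-1})$ for the rectangular window, $O(n^{-1}\ell^{-1})$ for Bartlett's and $O(n^{-1}\ell^{-3})$ for Parzen's. *For the Tukey–Hanning window, and for every other smooth nonpolynomial window, the expansion is valid to all orders.*

Section 2 states the main results and shows that they are sharp. Section 3 treats spectral density estimators and the block bootstrap. Section 4 contains the proofs.

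We close this section with the related literature. EEs for sums of weakly dependent vectors are due to Götze and Hipp [6], whose conditions are verified for several models in [7]. Götze and Künsch [8] and Lahiri [14] obtained second-order EEs for Studentized statistics and their bootstrap versions. The closest earlier results are the general-order EEs of Lahiri [15, 16]. All of these assume a conditional Cramér condition. It was observed in [15] that block averaging makes the condition for the quadratic part follow from the one for the $X_i$. Gaussian series are treated by Bentkus and Rudzkis [2] and by Velasco and Robinson [19]. Jirak, Wu and Zhao [12] characterize the validity of the second-order EE for non-Studentized sums of Bernoulli shifts. Without continuity assumptions, the best results known to us for lag-window Studentized sums are the bounds of order $n^{-1/2}$ of Cai, Lu and Zhang [4] and Jirak and Wu [11].

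Smoothing by a nonlinear term has been seen in other problems. Bentkus and Götze [3] obtained the rate $O(n^{-1})$ for quadratic forms of independent sums without Cramér's condition. Götze and van Zwet [9] analyzed a self-normalized sum of independent lattice variables. Zhang and Xia [21] showed that edge noise can replace Cramér's condition for network moments. Our symmetrization is that of Weyl [20] and Götze [5]. Conditioning on separating stretches is a standard device (cf. [6, 10]), and the discretization in the bootstrap proof follows Babu and Singh [1].

**2. Main results.** Let $X_i=g((\xi_{i+j})_{j\in\mathbb Z})$, where $g$ is measurable and $\{\xi_j\}$ is a strictly stationary sequence in a Polish space. Put $\mathcal D_i^j=\sigma\langle\xi_r:i\le r\le j\rangle$ and $X_{i,m}=E(X_i\mid\mathcal D_{i-m}^{i+m})$. Let $\beta(m)$ be the coefficient of absolute regularity between $\mathcal D_{-\infty}^0$ and $\mathcal D_m^\infty$. Write $h=\nabla H(\mu)$ and $\Sigma=\sum_j\operatorname{Cov}(X_0,X_j)$. The conditions involve a number $p$ and an integer $k\ge0$.

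CONDITIONS.

C.1. For some $\kappa>0$, $n^{\kappa}\le\ell\le n^{1-\kappa}$ for all large $n$.

C.2. (i) $E\|X_0\|^p<\infty$. (ii) $H$ is infinitely differentiable near $\mu$, and $\sigma^2\equiv h'\Sigma h>0$.

C.3. $E\|X_0-X_{0,m}\|=O(m^{-p})$.

C.4. $\beta(m)=O(m^{-p})$.

C.5. $E\|\mathcal L(\xi_1\mid\mathcal D_{-\infty}^0)-\mathcal L(\xi_1\mid\mathcal D_{1-m}^0)\|_{TV}=O(m^{-p})$.

K($k$). $K$ is even and vanishes outside $[-1,1]$, and $|K(y)-1|\le C|y|^q$ for some $q>0$. On some open interval $\mathcal O\subset(0,1)$, the derivative $K^{(k)}$ exists, is continuous and has no zero.

Conditions C.3–C.5 are the approximation, mixing and approximate Markov conditions of [6, 15]. The last two are taken in total variation, but the rates are polynomial instead of exponential. If the $\xi_j$ are independent, as in Theorem 3.2 of [15], then C.4 and C.5 are trivial. This covers linear processes with rapidly decreasing coefficients and any innovation law with enough moments. If $X_i$ is a function of $\xi_i$ and $\{\xi_j\}$ is a geometrically ergodic Markov chain, then C.3–C.5 hold for every $p$. The matrix $\Sigma$ may be singular. *There is no counterpart of the Cramér condition C.6 of [15].*

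The usual windows satisfy K($k$) as follows.

| Window | $k$ | $q$ |
|---|---|---|
| Rectangular | 0 | any |
| Bartlett | 1 | 1 |
| Trapezoidal | 1 | any |
| Parzen | 3 | 2 |
| Tukey–Hanning | any | 2 |
| Infinitely differentiable flat-top | any | any |

We set $T_n=0$ if (1.2) is undefined or exceeds $n$ in absolute value. The probability of this event is smaller than any of the remainders below. For a random variable $T$ with $J$ moments, define

$$\Psi_J(x;T)=\Phi(x)-\phi(x)\sum_{j=1}^J\frac{E\,\mathrm{He}_j(T)}{j!}\,\mathrm{He}_{j-1}(x),\tag{2.1}$$

where $\Phi$ and $\phi$ are the standard normal distribution function and density, and the $\mathrm{He}_j$ are the Hermite polynomials. This is the formal EE, arranged by degree. Its coefficients are moments of $T$, which can be computed by Taylor expansion. For $T_n$, the arrangement in powers of $n^{-1/2}$, of $b^{-1/2}$ and of the bias of $\hat\sigma_n^2$ is worked out in [16]. Put $x_n=\ell^{-1/2}\log n$, so that $x_n\to0$.

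THEOREM 2.1. *Assume* C.1 *and* K($k$). *There is $J_0=J_0(k,q,\kappa,d)$ with the following property. For each $J\ge J_0$ there is a finite $p=p(J,k,q,\kappa,d)$ such that* C.2–C.5 *imply*

$$\sup_{|x|\ge x_n}|P(T_n\le x)-\Psi_J(x;T_n)|=O(n^{-1}\ell^{-k}).\tag{2.2}$$

*The supremum over all $x\in\mathbb R$ is $O(n^{-1/2})$.*

We have not tried to minimize $p$. Since $\ell\ge n^\kappa$, the next statement is immediate.

COROLLARY 2.1. *Assume* C.1 *and* K(0). *Suppose that, on some subinterval of $(0,1)$, $K$ is infinitely differentiable and is not a polynomial. Then for every $A>0$ there are $J$ and $p$ such that, under* C.2–C.5, *the left side of* (2.2) *is $O(n^{-A})$.*

To describe the first correction, let $\ddot H$ be the Hessian of $H$ at $\mu$. Let $\mu_3=\sum_{i,j}E[h'(X_0-\mu)\,h'(X_i-\mu)\,h'(X_j-\mu)]$ and

$$p_1(x)=\frac{\mu_3}{6\sigma^3}(2x^2+1)+\frac{h'\Sigma\ddot H\Sigma h}{2\sigma^3}(x^2+1)-\frac{\operatorname{tr}(\ddot H\Sigma)}{2\sigma}.$$

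COROLLARY 2.2. *Under* C.1–C.5 *with $p$ large enough and* K(0),

$$\sup_{|x|\ge x_n}|P(T_n\le x)-\Phi(x)-n^{-1/2}p_1(x)\phi(x)|=O(\ell/n+\ell^{-q}).$$

The next result shows that the exponents of $\ell$ in $x_n$ and in (2.2) are the correct ones.

THEOREM 2.2. *Let the $X_i$ be independent with $P(X_i=\pm1)=1/2$, and let $H(x)=x$. Assume* C.1 *and* K($k$). *Fix $J$ and put $\Delta_n(x)=|P(T_n\le x)-\Psi_J(x;T_n)|$.*

(i) *For every $\varepsilon>0$, $\ \liminf_n\sqrt n\,\sup\{\Delta_n(x):x\ge\ell^{-1/2}n^{-\varepsilon}\}>0$.*

(ii) *Suppose that, for a fixed integer $D_0\ge1$, all the numbers $D_0\ell^kK(j/\ell)$, $j\in\mathbb Z$, are integers. If $\ell^{2k+3}(\log n)^2=o(n)$, then $\liminf_n n\ell^k\sup\{\Delta_n(x):1/2\le x\le2\}>0$.*

Part (ii) applies to the first four windows in the table.

REMARK. Theorem 2.1 and Corollary 2.2 also hold, with $k=0$ and $q=1$, for the *block weights* $a_{ij}=\mathbb 1(\lceil i/\ell\rceil=\lceil j/\ell\rceil)$. This is the Studentization used in Theorem 3.2 of [15]. The proofs below include this case.

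**3. Applications.**

3.1. *Spectral density estimators.* Let $d=1$, let $f$ be the spectral density of $\{X_i\}$, and fix $\omega\in[0,\pi]$. Define

$$\hat f_n=\frac1{2\pi n}\sum_{i,j=1}^nK\Big(\frac{j-i}\ell\Big)\cos(\omega(j-i))\,(X_i-\bar X_n)(X_j-\bar X_n),\qquad S_n=\frac{\hat f_n-E\hat f_n}{(\operatorname{Var}\hat f_n)^{1/2}}.$$

For $S_n$ no neighborhood of the origin has to be excluded.

THEOREM 3.1. *Assume* C.1, C.2(i), C.3–C.5, K($k$) *and $f(\omega)>0$. Let $J$ and then $p$ be large enough. Then*

$$\sup_{x\in\mathbb R}|P(S_n\le x)-\Psi_J(x;S_n)|=O\big((n\ell)^{-1/2}\ell^{-k/2}\big).$$

*If $\omega/\pi$ is rational, $\ell^{-k/2}$ may be replaced by $\ell^{-k}$. In particular, for the windows of Corollary* 2.1 *the expansion holds to every order.*

3.2. *Second-order correctness of the block bootstrap.* Consider the moving block bootstrap of Künsch [13] and Liu and Singh [17]. Assume for simplicity that $b$ is an integer. Let $U_i=\ell^{-1/2}(X_i+\dots+X_{i+\ell-1})$ for $1\le i\le n_1\equiv n-\ell+1$. Let $\bar U$ be their average and put $\hat\mu=\ell^{-1/2}\bar U$. Under $P_*$, let $U_1^*,\dots,U_b^*$ be drawn with replacement from $\{U_i-\bar U\}$. The mean of the bootstrap sample is then $\bar X^*=\hat\mu+\ell^{-1/2}\bar U^*$, where $\bar U^*=b^{-1}\sum_jU_j^*$. As in [8], put

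$$T_n^*=\frac{\sqrt n\,[H(\bar X^*)-H(\hat\mu)]}{\big\{b^{-1}\sum_{j=1}^b[\nabla H(\bar X^*)'(U_j^*-\bar U^*)]^2\big\}^{1/2}},$$

with the same convention as for $T_n$. Let $\hat t_\alpha$ be the $\alpha$-quantile of $T_n^*$ under $P_*$.

THEOREM 3.2. *Let $\varepsilon>0$. Assume* K(0) *and* C.1–C.5 *with $p$ large enough. Put $r_n=\ell/n+\ell^{-q}+\ell^{-1}n^{-1/2}$. Then*

$$\sup_{|x|\ge x_n}|P_*(T_n^*\le x)-P(T_n\le x)|=O_P(r_n),\tag{3.1}$$

*and, for every $\alpha\in(0,1)$ other than $1/2$,*

$$P(T_n\le\hat t_\alpha)=\alpha+O(n^\varepsilon r_n).\tag{3.2}$$

If $q\ge3$ and $\ell\asymp n^{1/4}$, then $r_n\asymp n^{-3/4}$. The rate $O_P(n^{-3/4+\varepsilon})$ was obtained in [8] under the conditional Cramér condition. By (3.2), bootstrap-$t$ confidence bounds have this accuracy for binary and count series as well.

**4. Proofs.** We take $\mu=0$ and, in statements about $T_n$, $\sigma=1$. Let $\iota=\sqrt{-1}$ and let $\|\cdot\|_s$ be the $L^s$ norm. The letters $C,c$ denote positive constants, and $n$ is always large.

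A quantity is called *negligible* if, for any prescribed $A$, it is $O(n^{-A})$ uniformly in the parameters under discussion, provided $p$ is large enough. In the same way, any given moment order $s$ is admissible if $p$ is large enough. Each proof uses finitely many values of $A$ and $s$.

By C.2(i), C.3 and Hölder's inequality,

$$\|X_i-X_{i,r}\|_s=O(r^{-A}).\tag{4.1}$$

Put $m=\lfloor\ell^{1/4}\rfloor$ and $Y_i=X_{i,m}$. Then $\|Y_i-X_{i,r}\|_s\le\|X_i-X_{i,r}\|_s$ for $r\le m$. In a polynomial of bounded degree whose coefficients are bounded by a fixed power of $n$, replacing the $X_i$ by the $Y_i$ causes a negligible change in $L^s$.

We often use the following standard consequence of absolute regularity, which we call *decoupling*. If $M$ random elements depend on $\xi$ through intervals at mutual distance at least $r$, then their joint law is within $(M-1)\beta(r)$ of the product of their laws in total variation.

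LEMMA 4.1. *A joint cumulant of fixed order of coordinates of $X_{i_1},\dots,X_{i_s}$ is $O((1+\max_{j,r}|i_j-i_r|)^{-A})$. For nonrandom vectors $c_i$ and matrices $c_{ij}$,*

$$\Big\|\sum c_i'X_i\Big\|_s^2\le C\sum\|c_i\|^2,\qquad\Big\|\sum(X_i'c_{ij}X_j-EX_i'c_{ij}X_j)\Big\|_s^2\le C\sum\|c_{ij}\|^2.\tag{4.2}$$

*The same holds for the $Y_i$, uniformly in $n$.*

PROOF. Split the indices at their largest gap, of length $r$ say. Apply (4.1) with radius $\lfloor r/3\rfloor$ and decouple the two groups. A joint cumulant of two independent groups vanishes, so the first assertion follows. For the $Y_i$, use the radius $\min(m,\lfloor r/3\rfloor)$.

For (4.2), take $s$ even and work coordinatewise. Expand the $s$th moment as a sum over partitions of products of cumulants. Because of the centering, every block of a contributing partition meets at least two of the $s$ factors. Fix the differences between the indices within each block. The cumulants are absolutely summable over these differences. There remains a sum, with one free index per block, of a product of $s$ coefficients, and each free index occurs in at least two of them. Summing over one index at a time by the Cauchy–Schwarz inequality bounds it by the product of the $s$ square-sum norms. □

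The next two lemmas cover two settings at once. In the first, $\omega=0$ and $h$ is as in C.2. In the second, $d=1$, $h=1$ and $\omega\in[0,\pi]$. In both, the spectral density $f$ of $\{h'X_i\}$ is positive at $\omega$.

Let $\tilde P$ be the law of the stationary Markov chain of order $2m$ that has the same $(2m+1)$-dimensional marginals as $\xi$. Replace the successive conditional laws one at a time and use C.5. This shows that the total variation distance between $P$ and $\tilde P$ on $\mathcal D_{-n}^{2n}$ is $O(nm^{-p})$, which is negligible. Moreover $(Y_i,X_{i,r})$, $r\le m$, has the same law under both measures. Within this range of indices, therefore, the following remain valid under $\tilde P$: the bound on $\|Y_i-X_{i,r}\|_s$, the bound $\beta(r)=O(r^{-A})$, and (4.2) for the $Y_i$.

Under $\tilde P$, the conditional law of $\xi$ on an interval $I$, given all other coordinates, depends only on the $2m$ coordinates on each side of $I$. Let $\xi^I$ be obtained by redrawing $\xi$ on $I$ from this conditional law. It has the same law as $\xi$. Put

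$$Y_i^I=Y_i(\xi^I),\qquad\delta_i=\delta_i^I=Y_i-Y_i^I.$$

The sequence $\delta$ vanishes outside the $m$-neighborhood of $I$. It depends only on $\xi$ in the $2m$-neighborhood of $I$ and on an independent randomization.

LEMMA 4.2. *Work under $\tilde P$. Let $I\subset[1,n]$ consist of $L\le\ell$ consecutive integers, and let $\tilde\delta$ be an independent copy of $\delta$.*

(i) *We have $\|\delta_i\|_8\le C\rho_i$, where $\rho_i=(1+\operatorname{dist}(i,I))^{-2}$. If $c_i$ and $c_{ij}$ are nonrandom with norms at most one, then*

$$\Big\|\sum c_i'\delta_i\Big\|_4\le C\sqrt L,\qquad\Big\|\sum\delta_i'c_{ij}\tilde\delta_j\Big\|_4\le CL.$$

(ii) *Put $\Xi=\sum_je^{\iota\omega j}h'\delta_j$, and define $\tilde\Xi$ in the same way from $\tilde\delta$. Let $|z|=1$, with $z$ real if $\omega\in\{0,\pi\}$. There is a fixed integer $L_0$ such that, for $L\ge L_0$,*

$$\|\operatorname{Re}(z\Xi)\|_2\ge c\sqrt L,\qquad\|\operatorname{Re}(z\bar\Xi\tilde\Xi)\|_2\ge cL.$$

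PROOF. Redrawing does not change $X_{i,r}$ when $r<\operatorname{dist}(i,I)$. Hence (4.1) gives the first bound. Use (4.2) for $i\in I$ and the triangle inequality for $i\notin I$. For arbitrary $c_i$ this gives

$$\Big\|\sum c_i'\delta_i\Big\|_4^2\le C\sum\rho_i\|c_i\|^2.$$

Since $\sum\rho_i\le CL$, the linear bound follows. Now apply the last inequality to $\delta$, conditionally on $\tilde\delta$, and then to $\tilde\delta$:

$$\Big\|\sum\delta_i'c_{ij}\tilde\delta_j\Big\|_4^2\le C\sum_i\rho_i\Big\|\sum_jc_{ij}\tilde\delta_j\Big\|_4^2\le CL^2.$$

For (ii), let $S=\sum_{j\in I}\operatorname{Re}(ze^{\iota\omega j})h'Y_j$. Up to a negligible error, $ES^2$ may be computed under $P$ with $X_j$ in place of $Y_j$. Thus $ES^2=\pi f(\omega)L+O(1)$ if $0<\omega<\pi$, and $ES^2=2\pi f(\omega)L+O(1)$ otherwise.

Let $\mathcal F$ be generated by the $\xi_i$, $i\notin I$. Suppose that $j\in I$ is at distance $r$ from the complement of $I$, and let $r_1=\min(m,\lfloor r/2\rfloor)$. Then $\|Y_j-X_{j,r_1}\|_2\le Cr^{-2}$. By decoupling, $X_{j,r_1}$ is within $O(r^{-8})$ in total variation of being independent of the pair of stretches that flank $I$. The covariance inequality for mixing $\sigma$-fields, with exponents 4 and 2, gives $\|E(X_{j,r_1}\mid\mathcal F)\|_2\le Cr^{-2}$. Summing over $j$ yields $\|E(S\mid\mathcal F)\|_2\le C$. Therefore

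$$E[S(\xi)-S(\xi^I)]^2=2E\operatorname{Var}(S\mid\mathcal F)\ge2\pi f(\omega)L-C.$$

By (i), the indices outside $I$ contribute $O(1)$ to $\|\operatorname{Re}(z\Xi)\|_2$. This proves the first inequality. The second follows by applying the first conditionally on $\tilde\Xi$. □

From now on $a_{ij}=K((j-i)/\ell)\cos(\omega(j-i))$. Block weights are also allowed, with $k=0$ and $\omega=0$. Choose an integer $j_0\ge1$ and a number $\vartheta\equiv j_0\omega\pmod{2\pi}$ as follows. If $\omega/\pi$ is rational, take $\vartheta=0$ and the least possible $j_0$. Otherwise use Dirichlet's approximation theorem to get $j_0\le\sqrt\ell$ and $|\vartheta|\le2\pi/\sqrt\ell$. Put

$$\tau=|\vartheta|+j_0/\ell.\tag{4.3}$$

Then $\ell^{-1}\le\tau\le C\ell^{-1/2}$. In the rational case $\tau\le C/\ell$, and $\tau=1/\ell$ when $\omega=0$. The next lemma takes the place of Cramér's condition.

LEMMA 4.3. *There are $\varepsilon_0,c>0$ with the following property. Fix $B>0$ and let*

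$$Q=\sum_{i=1}^nu_i'X_i+\sum_{i,j=1}^na_{ij}X_i'\Theta X_j,$$

*where $\Theta$ is symmetric and $\max_i\|u_i\|\le n^B$. Suppose that one of the following holds.*

(a) *$\omega=0$, and $\max_i\|u_i-uh\|+\sqrt\ell\|\Theta\|\le\varepsilon_0|u|$ for some $0<|u|\le\varepsilon_0$. In this case put $\gamma=\min(1,u^2\ell)$.*

(b) *$\|\Theta-vhh'\|\le\varepsilon_0|v|$ for some $0<|v|\le\varepsilon_0\tau^{-k}$. In this case put $\gamma=\min(1,v^2\ell^2)$.*

*Then $|Ee^{\iota Q}|\le e^{-cb\gamma}$, up to a negligible term. If the weights are block weights and the sums are restricted to $1\le i,j\le\ell$, then $|Ee^{\iota Q}|\le1-c\gamma$, up to a negligible term.*

PROOF. We may replace $X_i$ by $Y_i$ and $P$ by $\tilde P$. From $1-\cos y\ge y^2/2-y^4/24$ we get the following. Given $c_0,C_0>0$, there is $c_1>0$ such that

$$c_0y\le\|D\|_2\le\|D\|_4\le C_0y\ \text{ and }\ y\le c_1\quad\Longrightarrow\quad1-E\cos D\ge c_0^2y^2/4.\tag{4.4}$$

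Fix a nondegenerate compact interval $\mathcal O_0\subset\mathcal O$. For block weights take $K\equiv1$ on $\mathcal O=(0,1)$. Let $\varepsilon$ be a small constant such that the $10\varepsilon$-neighborhood of $\mathcal O_0$ lies in $\mathcal O$. The constant $\varepsilon_0$ is chosen last.

*Step 1: reduction to one cell.* Let $L_0\le L\le\varepsilon\ell$ and $I=\{\lceil\varepsilon\ell\rceil+1,\dots,\lceil\varepsilon\ell\rceil+L\}$. Let $s$ be an integer such that $s/\ell$ is within $\varepsilon$ of $\mathcal O_0$. Both $L$ and $s$ are specified below. Put $I_\nu=I+3\nu\ell$ for $0\le\nu<M\equiv\lfloor b/3\rfloor$. The $2m$-neighborhoods of $I_\nu$ and $I_\nu+s$ lie in the cell $(3\nu\ell,3\nu\ell+\ell]$ and are at least $\varepsilon\ell$ apart.

Let $\mathcal G$ be generated by the coordinates of $\xi$ outside $\bigcup I_\nu$ in case (a), and outside $\bigcup[I_\nu\cup(I_\nu+s)]$ in case (b). Given $\mathcal G$, the omitted intervals are independent. No term of $Q$ involves two cells. Hence, up to a $\mathcal G$-measurable term, $Q=\sum_\nu Q_\nu$ with conditionally independent $Q_\nu$.

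Define

$$\Delta_\nu=\begin{cases}Q(\xi)-Q(\xi^{I_\nu})&\text{in case (a)},\\[2pt] 2\sum_{i,j}a_{ij}(\delta_i^{I_\nu})'\Theta\,\delta_j^{I_\nu+s}&\text{in case (b)},\end{cases}\qquad\Gamma_\nu=E(\cos\Delta_\nu\mid\mathcal G).$$

In case (a), $|E(e^{\iota Q_\nu}\mid\mathcal G)|^2=\Gamma_\nu$. In case (b), $\Delta_\nu$ is the mixed second difference of $Q$ under redrawing on $I_\nu$ and on $I_\nu+s$. The linear part of $Q$ has canceled, because no $Y_i$ depends on both intervals. Now let $\eta_1,\eta_2$ be independent, with independent copies $\tilde\eta_1,\tilde\eta_2$. For bounded $F$, two applications of the Cauchy–Schwarz inequality give

$$|EF(\eta_1,\eta_2)|^4\le E\big[F(\eta_1,\eta_2)\overline{F(\tilde\eta_1,\eta_2)}\,\overline{F(\eta_1,\tilde\eta_2)}F(\tilde\eta_1,\tilde\eta_2)\big].$$

So in both cases $0\le\Gamma_\nu\le1$ and $|E(e^{\iota Q_\nu}\mid\mathcal G)|\le\Gamma_\nu^{1/4}$. The $\Gamma_\nu$ depend on stretches of $\xi$ that are at least $\ell/2$ apart. By decoupling and Jensen's inequality,

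$$|Ee^{\iota Q}|\le\prod_\nu(E\cos\Delta_\nu)^{1/4}+\text{negligible}.$$

For the last assertion of the lemma the same holds with the single factor $\nu=0$. It thus suffices to choose $L$ and $s$ so that

$$1-E\cos\Delta_\nu\ge c\gamma-\text{negligible}.\tag{4.5}$$

*Step 2: case* (a). Write $I$ for $I_\nu$, and consider the quadratic part of $\Delta_\nu$. The terms with $i\in I$ or $j\in I$ give the difference of two equally distributed quadratic forms with $O(L\ell)$ coefficients. By (4.2), this has $L^4$ norm $O(\|\Theta\|\sqrt{L\ell})$. The other terms sum to

$$\sum_{i\notin I}\delta_i'\Theta\sum_{j\notin I}a_{ij}(Y_j+Y_j^I),$$

whose $L^4$ norm is $O(\|\Theta\|\sqrt\ell)$ by Lemma 4.2(i) and Hölder's inequality. Therefore

$$\Big\|\Delta_\nu-u\sum h'\delta_i\Big\|_4\le C\varepsilon_0|u|\sqrt L.$$

For small $\varepsilon_0$, Lemma 4.2 shows that $\|\Delta_\nu\|_2$ and $\|\Delta_\nu\|_4$ are both comparable to $|u|\sqrt L$. Take $L=\lfloor\min(\varepsilon\ell,c_1^2u^{-2})\rfloor$, which is at least $L_0$ if $\varepsilon_0$ is small. Then (4.4) gives (4.5).

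*Step 3: case* (b). Let $\delta=\delta^I$ and let $\tilde\delta$ be an independent copy. Put $K_\omega(s)=e^{\iota\omega s}K(s/\ell)$. By stationarity and decoupling, $E\cos\Delta_\nu$ differs negligibly from $E\cos D(s)$, where

$$D(s)=2\sum_{i,j}\operatorname{Re}K_\omega(s+j-i)\;\delta_i'\Theta\tilde\delta_j.$$

All the $D(s)$ are defined on one probability space, so we may take differences in $s$. Let $\partial D(s)=D(s+j_0)-D(s)$. The coefficients of $\partial^r$ are *integers* whose absolute values sum to $2^r$. The function $y\mapsto|1-e^{\iota y}|$ is even and subadditive, and its square is $2(1-\cos y)$. Hence

$$1-E\cos\partial^rD(s_0)\le4^r\max_{0\le i\le r}\,[1-E\cos D(s_0+ij_0)].\tag{4.6}$$

Let $r$ be the least nonnegative integer with $|v|\tau^r\le\varepsilon_0$. Then $r\le k$. Write the $r$th difference of $y\mapsto e^{\iota\vartheta y}K((s+j_0y)/\ell)$ as an average of its $r$th derivative. Uniformly for $s/\ell$ in compact subsets of $\mathcal O$, we obtain

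$$\partial^rK_\omega(s)=\tau^re^{\iota\omega s}[K_r(s/\ell)+o(1)],\qquad K_r=\Big(\iota\alpha_1+\alpha_2\frac d{dy}\Big)^rK.\tag{4.7}$$

Here $\alpha_1=\vartheta/\tau$ and $\alpha_2=j_0/(\ell\tau)$, so $|\alpha_1|+|\alpha_2|=1$. In the rational case $K_r=K^{(r)}$.

For no such pair $(\alpha_1,\alpha_2)$ does $K_r$ vanish identically on $\mathcal O_0$. If $r\alpha_1\alpha_2=0$, this follows from K($k$). Otherwise $K(y)$ would be a nonzero polynomial times $e^{-\iota\alpha_1y/\alpha_2}$, which cannot be real on an interval. By compactness of the set of pairs, there is $y_0\in\mathcal O_0$ with $|K_r(y_0)|\ge c$. The functions $K_r$ are also uniformly bounded and equicontinuous near $\mathcal O_0$.

Take $s_0=\lfloor y_0\ell\rfloor$ and $z=e^{\iota\omega s_0}K_r(y_0)$. Note that $z$ is real if $\omega\in\{0,\pi\}$. All lags that occur in $\partial^rD(s_0)$ are within $3\varepsilon\ell$ of $y_0\ell$. So (4.7) gives

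$$\partial^rD(s_0)=2v\tau^r\Big[\operatorname{Re}(z\bar\Xi\tilde\Xi)+\sum\delta_i'c_{ij}\tilde\delta_j\Big],$$

where $\max\|c_{ij}\|$ is as small as we wish if $\varepsilon$ and $\varepsilon_0$ are small. By Lemma 4.2, the $L^2$ and $L^4$ norms of $\partial^rD(s_0)$ are then both comparable to $|v|\tau^rL$.

Take $L=\lfloor\min(\varepsilon\ell,\,c_1/(|v|\tau^r))\rfloor$, which is at least $L_0$ if $\varepsilon_0\le c_1/L_0$. If $r=0$, then $|v|\tau^rL\ge c\min(1,|v|\ell)$. If $r\ge1$, then $|v|\tau^r>\varepsilon_0\tau\ge\varepsilon_0/\ell$, so that $|v|\tau^rL\ge c$. By (4.4) and (4.6), one of the shifts $s=s_0+ij_0$ satisfies (4.5). □

We next express the statistics through a vector of fixed dimension. Put $\bar a_i=\ell^{-1}\sum_{j=1}^na_{ij}$ and $\bar a=n^{-1}\sum_i\bar a_i$. These numbers are bounded. Let $W=(W_1,W_2,W_3)$, where

$$W_1=\frac1{\sqrt n}\sum X_i,\qquad W_2=\frac1{\sqrt n}\sum\bar a_iX_i,\qquad W_3=\frac1{\sqrt{n\ell}}\sum a_{ij}(X_iX_j'-EX_iX_j').$$

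Symmetric matrices carry the trace inner product, and $d_1$ denotes the dimension of $W$. By (4.2), $\|W\|_s=O(1)$. With $\Sigma_n=n^{-1}\sum a_{ij}EX_iX_j'$, we have $\hat\Sigma_n=\mathcal S(W)$, where

$$\mathcal S(w)=\Sigma_n+b^{-1/2}w_3-b^{-1}(w_1w_2'+w_2w_1'-\bar aw_1w_1').$$

Put $R=n^{\kappa\min(q,1/4)/3}$. Then $P(\|W\|>R)$ is negligible. On $\{\|W\|\le2R\}$ we have $T_n=\mathcal T(W)$, where

$$\mathcal T(w)=\frac{N(w_1)}{\sqrt{G(w)}},\qquad N(w_1)=\sqrt n\,[H(\mu_n+n^{-1/2}w_1)-H(\mu_n)],\qquad G(w)=h_w'\mathcal S(w)h_w,\tag{4.8}$$

and $h_w=\nabla H(\mu_n+n^{-1/2}w_1)$. Here $\mu_n=0$; the symbol is kept for use with the bootstrap. Lemma 4.1 and K($k$) give $\Sigma_n=\Sigma+O(\ell^{-q}+n^{-1})$. Hence

$$\|\mu_n\|+\|\Sigma_n-\Sigma\|+b^{-1/2}=O(R^{-3}).\tag{4.9}$$

It follows that $G=1+O(R^{-2})$ on $\{\|w\|\le2R\}$ and that

$$\mathcal T(w)=w_1'g_n(b^{-1/2}w),\qquad g_n(0)=h+O(R^{-3}),\tag{4.10}$$

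where each derivative of $g_n$ is bounded, uniformly in $n$, on a fixed neighborhood of the origin. In particular, the moments of $T_n$ are bounded.

In the setting of Section 3.1, $2\pi\hat f_n=\mathcal S(W)$, so that

$$S_n=s_n^{-1}[W_3+b^{-1/2}\mathcal P(W_1,W_2)].\tag{4.11}$$

Here $\mathcal P$ is a quadratic polynomial with bounded coefficients, and $s_n^2=\operatorname{Var}W_3+O(b^{-1/2})$. Lemma 4.3 with $v=(n\ell)^{-1/2}$ shows that $|Ee^{\iota W_3}|$ is bounded away from one. Hence $c\le s_n\le C$.

LEMMA 4.4. *Let $\psi(t)=Ee^{\iota t\cdot W}$, $t=(t_1,t_2,t_3)$. There is $\varepsilon_1>0$ such that, for each fixed $B$, $\psi(t)$ is negligible whenever $\|t\|\le n^B$ and one of the following holds for some $\lambda$ with $|\lambda|\ge(\log n)^{2/3}$:*

(a) *$\omega=0$, $\ \|t-\lambda(h,0,0)\|\le\varepsilon_1|\lambda|$ and $|\lambda|\le\varepsilon_1\sqrt n$;*

(b) *$\|t_3-\lambda hh'\|\le\varepsilon_1|\lambda|$ and $|\lambda|\le\varepsilon_1\sqrt{n\ell}\,\tau^{-k}$.*

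PROOF. Apply Lemma 4.3 with $u_i=n^{-1/2}(t_1+\bar a_it_2)$ and $\Theta=(n\ell)^{-1/2}t_3$. Take $u=\lambda/\sqrt n$ in case (a) and $v=\lambda/\sqrt{n\ell}$ in case (b). In both cases $b\gamma=\min(b,\lambda^2)\ge(\log n)^{4/3}$. □

In any dimension, let $\chi$ be a smooth function with values in $[0,1]$ that equals one on the unit ball and vanishes outside the ball of radius two.

LEMMA 4.5. *The following are negligible:*

(i) *$Ee^{\iota\lambda T_n}$, for $\log n\le|\lambda|\le\varepsilon_1\sqrt n$;*

(ii) *$E\big[e^{\iota\lambda T_n}\chi(W/R)\,\chi(4[N(W_1)-y]/y)\big]$, for $n^{-1}\le|y|\le n$ and*

$$\sqrt b\,(\log n)^{3/4}\le|\lambda y|\le\varepsilon_1n\ell^k;$$

(iii) *$Ee^{\iota\lambda S_n}$, for $\log n\le|\lambda|\le\varepsilon_1s_n\sqrt{n\ell}\,\tau^{-k}$.*

PROOF. In (i) and (iii) we may insert the factor $\chi(W/R)$. Each expectation then has the form

$$EF(W)=(2\pi)^{-d_1}\int\hat F(t)\psi(t)\,dt,\qquad\hat F(t)=\int e^{-\iota t\cdot w}F(w)\,dw.$$

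The function $F$ is supported in $\{\|w\|\le2R\}$, and its derivatives of order $j$ are $O(n^{Bj})$ for a fixed $B$. So the region $\|t\|>n^{B+1}$ contributes negligibly. It suffices to show that $\hat F(t)$ is negligible at each remaining $t$ not covered by Lemma 4.4.

We use the following consequence of integration by parts. Let $|\lambda|\ge1$. Suppose that $F_0$ is supported in the ball of radius two and has derivatives of order $j$ bounded by $C_j|\lambda|^j$. Then, at frequencies of norm at least $\varepsilon_1|\lambda|$, the Fourier transform of $F_0(\cdot/R)$ is $O(R^{d_1-j})$ for every $j$.

For (i), (4.10) shows that $w\mapsto\mathcal T(Rw)-Rh'w_1$ has bounded derivatives on $\{\|w\|\le2\}$. Hence $F(w)=e^{\iota\lambda h'w_1}F_0(w/R)$, with $F_0$ as above. So $\hat F(t)$ is negligible unless $t$ satisfies Lemma 4.4(a).

For (ii), fix $(w_1,w_2)$ such that $F(w_1,w_2,\cdot)$ is not identically zero. Then $|y|/2\le|N(w_1)|\le3|y|/2$. Put $G_0=G(w_1,w_2,0)$ and $\lambda_1=-\lambda N(w_1)/(2\sqrt b)$. We have

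$$\lambda\mathcal T(w)=\lambda N(w_1)G_0^{-1/2}+\lambda_1\,[h'w_3h+e(w)],$$

where

$$e(w)=h_w'w_3h_w\int_0^1[G_0+s(G-G_0)]^{-3/2}\,ds-h'w_3h.$$

By (4.9), $e$ has bounded derivatives as a function of $w_3/R$. So the Fourier transform of $F$ in $w_3$ alone is negligible unless $\|t_3-\lambda_1hh'\|\le\varepsilon_1|\lambda_1|$. Since $\tau=1/\ell$, the hypothesis places $|\lambda_1|$ in the range of Lemma 4.4(b). If $t$ is not covered by that lemma, the partial transform is therefore negligible for every $(w_1,w_2)$, and so is $\hat F(t)$.

By (4.11), the same argument proves (iii), with $\lambda_1=\lambda/s_n$ and $e=0$. □

The Fourier–Stieltjes transform of (2.1) is $\hat\Psi_J(\lambda)=e^{-\lambda^2/2}\sum_{j=0}^JE\,\mathrm{He}_j(T)(\iota\lambda)^j/j!$.

LEMMA 4.6. *Let $T=T_n$ or $T=S_n$. For every $A>0$ there is $J_0$ such that, for each $J\ge J_0$ and $p$ large enough,*

$$\int_{|\lambda|\le\log n}|Ee^{\iota\lambda T}-\hat\Psi_J(\lambda)|\,\frac{d\lambda}{|\lambda|}=O(n^{-A}\log n).$$

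PROOF. We first show that there are polynomials $P_A=P_{A,n}$, of degree at most some $J_0=J_0(A)$, such that

$$Ee^{\iota\lambda T}=e^{-\lambda^2/2}P_A(\lambda)+O(n^{-A}),\qquad|\lambda|\le\log n.\tag{4.12}$$

Place $M\asymp b^{1/2}$ blocks of length $\lfloor\ell b^{1/2}\rfloor$ in $[1,n]$, as many as fit, separated by gaps of length $\lfloor\ell b^{1/4}\rfloor$. Replace the $X_i$ by the $Y_i$. Let $Z_j$ be the sum of those terms of $h'W_1$ (for $T_n$) or of $W_3/s_n$ (for $S_n$) whose indices lie in the $j$th block. By (4.2), the terms left out have $L^s$ norm $O(b^{-1/8})$. Taylor expansion of (4.10), or (4.11), gives

$$T=\sum_{j=1}^MZ_j+\mathcal R+O(n^{-A-1})\quad\text{in }L^1.$$

Here $\mathcal R$ is a polynomial of bounded degree in the $Y_i$, with coefficients bounded by a power of $n$. For a fixed $\eta>0$ we have $\|\mathcal R\|_s=O(n^{-\eta})$. The $Z_j$ are centered and identically distributed, with $\|Z_j\|_s=O(M^{-1/2})$ and $M\operatorname{Var}Z_1=1+O(n^{-\eta})$.

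Expand $e^{\iota\lambda\mathcal R}$ to a fixed order and multiply out. This produces polynomially many monomials $\Pi$ of bounded degree in the coordinates of the $Y_i$. It therefore suffices to approximate each $E[\Pi e^{\iota\lambda\sum Z_j}]$ by $e^{-\lambda^2/2}$ times a polynomial of bounded degree, to any prescribed polynomial accuracy.

Only a bounded number $r$ of blocks lie within distance $\ell$ of an index occurring in $\Pi$. Let $Z^\dagger$ be the sum of their $Z_j$. Decouple the other blocks, using the Cauchy–Schwarz inequality to handle $\Pi$. This gives

$$E[\Pi e^{\iota\lambda\sum Z_j}]=(Ee^{\iota\lambda Z_1})^{M-r}\,E[\Pi e^{\iota\lambda Z^\dagger}]+\text{negligible}.$$

The last expectation equals its Taylor polynomial of degree $s-1$, up to $O((|\lambda|M^{-1/2})^s)$. Also $(M-r)\log Ee^{\iota\lambda Z_1}$ equals $-\lambda^2/2$ plus a polynomial with coefficients $O(n^{-\eta}+M^{-1/2})$, up to $O(M(|\lambda|M^{-1/2})^s)$. Taking $s$ large and expanding the exponential proves (4.12).

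It remains to identify $P_A$. The function $F(\lambda)=e^{\lambda^2/2}Ee^{\iota\lambda T}$ has bounded derivatives on $[-1,1]$. Its Taylor coefficients at zero are $\iota^jE\,\mathrm{He}_j(T)/j!$. Let $J\ge J_0$, $A_1=(J+1)A$ and $y=n^{-A}$. On $[-1,1]$,

$$P_A-P_{A_1}=O(y),\qquad F-P_{A_1}=O(y^{J+1}).$$

All norms on polynomials of bounded degree are equivalent. So the coefficients of $P_A-P_{A_1}$ are $O(y)$, and $P_{A_1}$ has bounded derivatives on $[-1,1]$. The Taylor polynomial of degree $J$ of $F-P_{A_1}$ is then $O(y^{J+1})$ on $[-y,y]$, so its $j$th coefficient is $O(y^{J+1-j})=O(y)$.

Consequently $Ee^{\iota\lambda T}-\hat\Psi_J(\lambda)=O(n^{-A})$ for $|\lambda|\le\log n$. This difference is also $O(|\lambda|)$, and the lemma follows. □

PROOF OF THEOREM 2.1. Let $F$ be the distribution function of $T_n$, and let $\Psi=\Psi_J(\cdot\,;T_n)$. Put $d_n=(n\ell^k)^{-1}$ and $\Lambda_0=\varepsilon_1\sqrt n$. Since the moments of $T_n$ are bounded, the first two derivatives of $\Psi$ are $O(e^{-x^2/4})$, and $\hat\Psi(\lambda)=O(e^{-\lambda^2/4})$. By Lemmas 4.5(i) and 4.6,

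$$\int_{|\lambda|\le\Lambda_0}|Ee^{\iota\lambda T_n}-\hat\Psi(\lambda)|\,\frac{d\lambda}{|\lambda|}=O(d_n).\tag{4.13}$$

Esseen's smoothing inequality now gives the uniform bound $O(n^{-1/2})$.

The function $F$ is monotone and the tails of $\Psi$ beyond $\pm\log n$ are negligible. So it is enough to prove (2.2) for $x_n\le|x|\le\log n$. Let $\zeta$ be a symmetric random variable, independent of the data, whose characteristic function $\varphi$ is infinitely differentiable and vanishes outside $[-1,1]$. Put

$$\Lambda=\frac{\varepsilon_1n\ell^k}{2(1+|x|)},\qquad F_\Lambda(y)=P(T_n+\zeta/\Lambda\le y).$$

We claim that

$$F_\Lambda(y)=\Psi(y)+O(d_n)\qquad\text{for }|y-x|\le|x|/2.\tag{4.14}$$

By symmetry, $E\Psi(y-\zeta/\Lambda)=\Psi(y)+O(\Lambda^{-2})$, and $\Lambda^{-2}=o(d_n)$. By Fourier inversion,

$$F_\Lambda(y)-E\Psi(y-\zeta/\Lambda)=\int e^{-\iota\lambda y}\,[Ee^{\iota\lambda T_n}-\hat\Psi(\lambda)]\,\frac{\varphi(\lambda/\Lambda)}{-2\pi\iota\lambda}\,d\lambda.$$

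Split the integrand by means of $\chi(2\lambda/\Lambda_0)$. The low-frequency part is $O(d_n)$ by (4.13). In the high-frequency part, the contribution of $\hat\Psi$ is negligible. What remains is $E\rho(T_n-y)$, where

$$\rho(u)=\int e^{\iota\lambda u}\varphi_1(\lambda)\,d\lambda,\qquad\varphi_1(\lambda)=\frac{[1-\chi(2\lambda/\Lambda_0)]\,\varphi(\lambda/\Lambda)}{-2\pi\iota\lambda}.$$

The function $\varphi_1$ is supported in $\{\Lambda_0/2\le|\lambda|\le\Lambda\}$, and $|\varphi_1^{(j)}(\lambda)|\le C_j|\lambda|^{-1-j}$. Hence $\int|\varphi_1|=O(\log n)$, and $|\rho(u)|\le C_j(\sqrt n|u|)^{-j}$ for $j\ge1$.

Since $\sqrt n|y|\ge\sqrt b$, the value $\rho(T_n-y)$ is negligible unless $|T_n-y|\le|y|/8$. If this inequality holds and $\|W\|\le R$, then $|N(W_1)-y|\le|y|/4$, because $G=1+o(1)$. Thus we may insert the two cutoff factors of Lemma 4.5(ii) into $E\rho(T_n-y)$ at negligible cost. On the support of $\varphi_1$,

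$$\tfrac14\varepsilon_1\sqrt b\,\log n\le|\lambda y|\le\varepsilon_1n\ell^k.$$

So Lemma 4.5(ii) shows that $E\rho(T_n-y)$ is negligible. This proves (4.14).

To remove the smoothing, note that $\Lambda|x|\ge c\sqrt n$. Choose $C_0$ with $P(|\zeta|\le C_0)\ge1/2$. For $|y-x|\le|x|/4$, (4.14) gives

$$P(|T_n-y|\le1/\Lambda)\le2P\big(|T_n+\zeta/\Lambda-y|\le(1+C_0)/\Lambda\big)\le C(d_n+\Lambda^{-1}e^{-x^2/16})\le Cd_n.$$

Therefore

$$|F(x)-F_\Lambda(x)|\le P(|T_n-x|\le|\zeta|/\Lambda)\le Cd_nE(1+|\zeta|)+P(|\zeta|>\Lambda|x|/4)=O(d_n).$$

Together with (4.14), this is (2.2). □

PROOF OF COROLLARY 2.2. Put $U=h'W_1$, $V=b^{-1/2}h'W_3h$ and $e_n=b^{-1}+\ell^{-q}$. Expanding (4.8) gives, in $L^s$,

$$T_n=U+n^{-1/2}\big[\tfrac12W_1'\ddot HW_1-U\,h'\Sigma\ddot HW_1\big]-\tfrac12UV+O(e_n).\tag{4.15}$$

By Lemma 4.1, $\operatorname{Cov}W_1=\Sigma+O(e_n)$. The third cumulants of $W_1$ are $O(b^{-1/2})$, and the higher ones are $O(b^{-1})$. Furthermore,

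$$\begin{gathered}\operatorname{cum}(U,U,U)=n^{-1/2}\mu_3+O(e_n),\qquad\operatorname{cum}(V,U)=n^{-1/2}\mu_3+O(e_n),\\ \operatorname{cum}(V,U^{[r]})=O(b^{-1})\quad(r\ge2),\end{gathered}\tag{4.16}$$

where $U^{[r]}$ stands for $r$ copies of $U$. For the last bound, let $z_i=h'X_i$ and $S=\sum z_i$. Then $\operatorname{cum}(z_iz_j,S^{[r]})$ equals $\operatorname{cum}(z_i,z_j,S^{[r]})$ plus a sum of bounded products $\operatorname{cum}(z_i,S^{[r_1]})\operatorname{cum}(z_j,S^{[r-r_1]})$. Its sum over $|i-j|\le\ell$ is $O(n\ell)$, and the normalizing factor is $n^{-1-r/2}$.

Let $F$ be a polynomial. We use the identity $E[VF_0(U)]=\sum_{r\ge1}\operatorname{cum}(V,U^{[r]})EF_0^{(r)}(U)/r!$ with $F_0(x)=xF^{(1)}(x)$. By (4.16) and Gaussian integration by parts,

$$\begin{aligned}EF(U)&=\int F\phi+\frac{\mu_3}{6\sqrt n}\int(x^2-1)F^{(1)}\phi+O(e_n),\\ E[F^{(1)}(U)UV]&=\frac{\mu_3}{\sqrt n}\int x^2F^{(1)}\phi+O(e_n).\end{aligned}$$

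In the term arising from the bracket in (4.15), we may replace $W_1$ by an $N(0,\Sigma)$ vector at a cost $O(e_n)$. The conditional mean of the bracket given $U=x$ is then $\frac12\operatorname{tr}(\ddot H\Sigma)-\frac12h'\Sigma\ddot H\Sigma h\,(x^2+1)$. Adding the terms gives

$$EF(T_n)=\int F\,d(\Phi+n^{-1/2}p_1\phi)+O(e_n).$$

Take $F=\mathrm{He}_1,\dots,\mathrm{He}_J$, with $J\ge3$. It follows that $\Psi_J(\cdot\,;T_n)=\Phi+n^{-1/2}p_1\phi+O(e_n)$ uniformly. Now apply Theorem 2.1 with $k=0$. □

PROOF OF THEOREM 2.2. By the preceding proof, the density of $\Psi_J(\cdot\,;T_n)$ tends to $\phi$ uniformly. So it suffices to find, in a bounded part of the stated range, an interval of length $cn^{-1/2}$, respectively $c/(n\ell^k)$, that contains $T_n$ with negligible probability. Let $S=\sum X_i$, so that $\sqrt nT_n=S/\hat\sigma_n$.

(i) We may assume $\varepsilon<\kappa/2$. Since $\Sigma_n=1$, we have $|\hat\sigma_n-1|\le n^{\varepsilon/2}b^{-1/2}$ outside an event of negligible probability. Let $j=\lceil n^{-\varepsilon}\sqrt b\rceil$. Outside that event, $\sqrt nT_n\in[j+\frac14,j+\frac34]$ would imply $|S-\sqrt nT_n|=O(n^{-\varepsilon/2})$. This is impossible because $S$ is an integer.

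(ii) Let $a=\sum_{j\in\mathbb Z}K(j/\ell)$, $Q=\sum a_{ij}X_iX_j$ and $V=\sum_i(a-\ell\bar a_i)X_i$. The sum $V$ has at most $2\ell$ nonzero coefficients, each $O(\ell)$. By Hoeffding's inequality, $|V|\le\ell^{3/2}\log n$ outside an event of negligible probability. We may also assume $2/3\le\hat\sigma_n^2\le3/2$. From (1.1), when $T_n\ne0$,

$$T_n^{-2}=\frac Q{S^2}-c_n+\frac{2V}{nS},\qquad c_n=\frac{2a-\ell\bar a}n=o(1).$$

Put $d_n=(D_0n\ell^k)^{-1}$. Suppose that $T_n>0$ and $T_n^{-2}-1+c_n\in[d_n/8,d_n/4]$. This says that $T_n$ lies in a certain interval near 1 whose length is of order $d_n$. Then $n/2\le S^2\le2n$, and $2V/(nS)=o(d_n)$ by the assumption on $\ell$. Hence $0<Q-S^2<(D_0\ell^k)^{-1}$. This is impossible because $D_0\ell^k(Q-S^2)$ is an integer. □

PROOF OF THEOREM 3.1. Apply Esseen's inequality on $\{|\lambda|\le\varepsilon_1s_n\sqrt{n\ell}\,\tau^{-k}\}$. By Lemmas 4.5(iii) and 4.6, the error is $O((n\ell)^{-1/2}\tau^k)$. Now use the bounds on $\tau$ that follow (4.3). □

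PROOF OF THEOREM 3.2. We may assume that $\varepsilon\le\kappa/4$ and $n^\varepsilon r_n\to0$. Put

$$\Sigma^*=E_*U_1^*U_1^{*\prime},\qquad W_1^*=W_2^*=b^{-1/2}\sum U_j^*,\qquad W_3^*=b^{-1/2}\sum(U_j^*U_j^{*\prime}-\Sigma^*).$$

Then $T_n^*$ has the form (4.8), with $\mu_n=\hat\mu$, $\Sigma_n=\Sigma^*$ and $\bar a=1$. We verify the ingredients of the proof of Theorem 2.1 under $P_*$.

Divide $\{1,\dots,n_1\}$ into residue classes modulo $3\ell$. Each class has at least $b/4$ elements. After $X_i$ is replaced by $Y_i$, decoupling shows that the $U_i$ in one class are independent up to a negligible total variation error.

*Moments.* Consider the monomials $\Pi$ on $\mathbb R^d$ up to a large fixed degree, and let

$$\varrho_n=1+\sqrt b\,\max_\Pi\Big|n_1^{-1}\sum_i\Pi(U_i)-E\Pi(U_1)\Big|.$$

Rosenthal's inequality, applied in each class, gives $\|\varrho_n\|_s=O(1)$. So $P(\varrho_n>n^\varepsilon)$ is negligible. On $\{\varrho_n\le n^\varepsilon\}$, the required moments of $U_1^*$ and $W^*$ are bounded, and $\|\bar U\|\le1$.

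By Lemma 4.1, the second moments of $U_1$, and $\sqrt\ell$ times its third moments, are within $O(\ell^{-1})$ of their limits. Put $\mu_3^*=\sqrt\ell\,E_*[\nabla H(\hat\mu)'U_1^*]^3$. On the same event,

$$\|\hat\mu\|+\|\Sigma^*-\Sigma\|\le C(\ell^{-1}+\varrho_nb^{-1/2}),\qquad|\mu_3^*-\mu_3|\le C(\ell^{-1}+\varrho_n\sqrt{\ell/b}).\tag{4.17}$$

In particular, (4.9) holds.

*Characteristic function.* Let $B_i=\sqrt\ell\,U_i$. Then

$$|E_*e^{\iota t\cdot W^*}|=\Big|n_1^{-1}\sum_i\exp\{\iota(u_0'B_i+B_i'\Theta B_i)\}\Big|^b,\tag{4.18}$$

where $u_0=n^{-1/2}(t_1+t_2-2t_3\bar U)$ and $\Theta=(n\ell)^{-1/2}t_3$. Let $\mathcal A$ be the nonrandom set of pairs $(u_0,\Theta)$ that satisfy the hypotheses of Lemma 4.3 with $k=0$, $u_i\equiv u_0$ and $b\gamma\ge(\log n)^{4/3}$. If $\varepsilon_1$ is small and $\|\bar U\|\le1$, then every $t$ in Lemma 4.4, with $k=0$, yields a pair in $\mathcal A$.

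For $(u_0,\Theta,y)\in\mathcal A\times[0,2\pi]$, put

$$V_i=1-\cos(u_0'B_i+B_i'\Theta B_i-y)\in[0,2].$$

The last assertion of Lemma 4.3 gives $EV_i\ge\gamma_0\equiv c(\log n)^{4/3}/b$. By Chernoff's inequality, the average of $M$ independent copies of $V_i$ is below $\gamma_0/2$ with probability at most $e^{-M\gamma_0/16}$. Applying this in each residue class shows that $P(n_1^{-1}\sum V_i<\gamma_0/3)$ is negligible.

Take a union bound over an $n^{-7}$-net of $\mathcal A\times[0,2\pi]$, which has polynomial size. Outside an event of negligible probability, $\max_i\|X_i\|\le n$, and then the $V_i$ are $O(n^4)$-Lipschitz in the parameters. Hence, outside an event of negligible probability, $n_1^{-1}\sum V_i\ge\gamma_0/4$ for all parameters simultaneously. Let $y$ be the argument of the average in (4.18). Then (4.18) is at most $e^{-b\gamma_0/4}$. So Lemma 4.4 holds for $W^*$.

*Conclusion.* Let $\mathcal E_n$ be the intersection of the two favorable events above. Its complement has negligible probability, and the following statements hold uniformly on $\mathcal E_n$. Lemma 4.5(i) and (ii) follow as before. The proof of Lemma 4.6 applies with $M=b$ and $Z_j=b^{-1/2}h'U_j^*$, the independent variables $U_j^*$ taking the place of the blocks. Hence (2.2) holds for $T_n^*$ under $P_*$, with $k=0$.

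Since $W^*$ is a normalized sum of $b$ independent vectors, its cumulants of order $r$ are $O(b^{1-r/2})$. Replace $\mu,\Sigma,\mu_3$ by $\hat\mu,\Sigma^*,\mu_3^*$, and normalize $H$ accordingly. Then (4.15) and (4.16) hold with $e_n=b^{-1}$. So the proof of Corollary 2.2 gives

$$P_*(T_n^*\le x)=\Phi(x)+n^{-1/2}p_1^*(x)\phi(x)+O(b^{-1}),\qquad|x|\ge x_n,$$

where $p_1^*$ is $p_1$ evaluated at these bootstrap parameters. By (4.17), on $\mathcal E_n$,

$$\sup_{|x|\ge x_n}|P_*(T_n^*\le x)-\Phi(x)-n^{-1/2}p_1(x)\phi(x)|\le C(\varrho_nb^{-1}+\ell^{-1}n^{-1/2}).\tag{4.19}$$

Since $\varrho_n=O_P(1)$, Corollary 2.2 now gives (3.1).

Finally, let $t_\alpha$ be the solution of $\Phi+n^{-1/2}p_1\phi=\alpha$ near $\Phi^{-1}(\alpha)\ne0$. The derivative of the left side is bounded away from zero there. By (4.19), $|\hat t_\alpha-t_\alpha|\le Cn^\varepsilon r_n$ on $\mathcal E_n$. Corollary 2.2, applied at the two points $t_\alpha\pm Cn^\varepsilon r_n$, yields (3.2). □

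## REFERENCES

[1] BABU, G. J. and SINGH, K. (1984). On one term Edgeworth correction by Efron's bootstrap. *Sankhyā Ser. A* **46** 219–232.

[2] BENTKUS, R. and RUDZKIS, R. (1982). On the distribution of some statistical estimates of spectral density. *Theory Probab. Appl.* **27** 795–814.

[3] BENTKUS, V. and GÖTZE, F. (1996). Optimal rates of convergence in the CLT for quadratic forms. *Ann. Probab.* **24** 466–490.

[4] CAI, Z.-J., LU, C. and ZHANG, Z.-S. (2026). Sharp Berry–Esseen bounds for weakly dependent sums under Bartlett studentization. arXiv:2612.05957.

[5] GÖTZE, F. (1979). Asymptotic expansions for bivariate von Mises functionals. *Z. Wahrsch. Verw. Gebiete* **50** 333–355.

[6] GÖTZE, F. and HIPP, C. (1983). Asymptotic expansions for sums of weakly dependent random vectors. *Z. Wahrsch. Verw. Gebiete* **64** 211–239.

[7] GÖTZE, F. and HIPP, C. (1994). Asymptotic distribution of statistics in time series. *Ann. Statist.* **22** 2062–2088.

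[8] GÖTZE, F. and KÜNSCH, H. R. (1996). Second-order correctness of the blockwise bootstrap for stationary observations. *Ann. Statist.* **24** 1914–1933.

[9] GÖTZE, F. and VAN ZWET, W. R. (2006). An expansion for a discrete non-lattice distribution. In *Frontiers in Statistics*. Imperial College Press, London. arXiv:2103.12018.

[10] JIRAK, M. (2016). Berry–Esseen theorems under weak dependence. *Ann. Probab.* **44** 2024–2063.

[11] JIRAK, M. and WU, W. B. (2026). Uniform and nonuniform Berry–Esseen bounds for Studentized sums and U-statistics under weak dependence. arXiv:2612.09246.

[12] JIRAK, M., WU, W. B. and ZHAO, O. (2021). Sharp connections between Berry–Esseen characteristics and Edgeworth expansions for stationary processes. *Trans. Amer. Math. Soc.* **374** 4129–4183.

[13] KÜNSCH, H. R. (1989). The jackknife and the bootstrap for general stationary observations. *Ann. Statist.* **17** 1217–1241.

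[14] LAHIRI, S. N. (1996). On Edgeworth expansion and moving block bootstrap for Studentized M-estimators in multiple linear regression models. *J. Multivariate Anal.* **56** 42–59.

[15] LAHIRI, S. N. (2007). Asymptotic expansions for sums of block-variables under weak dependence. *Ann. Statist.* **35** 1324–1350.

[16] LAHIRI, S. N. (2010). Edgeworth expansions for studentized statistics under weak dependence. *Ann. Statist.* **38** 388–434.

[17] LIU, R. Y. and SINGH, K. (1992). Moving blocks jackknife and bootstrap capture weak dependence. In *Exploring the Limits of Bootstrap* 225–248. Wiley, New York.

[18] SINGH, K. (1981). On the asymptotic accuracy of Efron's bootstrap. *Ann. Statist.* **9** 1187–1195.

[19] VELASCO, C. and ROBINSON, P. M. (2001). Edgeworth expansions for spectral density estimates and Studentized sample mean. *Econometric Theory* **17** 497–539.

[20] WEYL, H. (1916). Über die Gleichverteilung von Zahlen mod. Eins. *Math. Ann.* **77** 313–352.

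[21] ZHANG, Y. and XIA, D. (2022). Edgeworth expansions for network moments. *Ann. Statist.* **50** 726–753.
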